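\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\Gamma\backslash\mathbb{H}}
\newcommand{\Ad}{\mathrm{Ad}^2}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}

\title[]{Effective equidistribution of Hecke--Maa{\ss} newforms against arbitrary $L^2$ test functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every square-integrable test function on the modular surface, we prove that the mass of all but a power-small proportion of Hecke--Maa{\ss} newforms equidistributes at essentially the optimal rate, with an error that depends on the test function only through its $L^2$ norm. A localized version gives equidistribution on any prescribed measurable set whose mean width exceeds the Planck scale by a small power. Both results come from sharp mean square bounds, which we obtain by comparing the quantum variance with a variance over closed geodesics.
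\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Put $\Gamma=\mathrm{SL}_2(\Z)$, and equip $\X$ with the measure $d\mu=y^{-2}dxdy$, of total mass $\frac{\pi}{3}$. We let $\varphi$ run over an orthonormal basis of Hecke--Maa{\ss} newforms, with Laplace eigenvalues $\lambda_\varphi=\frac14+t_\varphi^2$, and we write $d\mu_\varphi=|\varphi|^2d\mu$. About $M/12$ of these forms have $\lambda_\varphi\le M$. Because $|\varphi|^2$ is square-integrable, the difference
\[
D_\varphi(\Psi)=\mu_\varphi(\Psi)-\frac3\pi\mu(\Psi)
\]
is defined for each $\Psi\in L^2(\X,\mu)$. By the work of Lindenstrauss \cite{Lin} and Soundararajan \cite{Sound} on quantum unique ergodicity, it tends to zero when $\Psi$ is bounded and continuous. The expected size is $\lambda_\varphi^{-1/4+o(1)}$, and the variance formula of Sarnak and Zhao \cite{SZ} shows that the exponent $\frac14$ cannot be increased.

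Thorner \cite[Theorem 1.1]{Thorner} obtained a rate of convergence in the presence of Landau--Siegel zeros. He also proved, for $\delta>2$, that $D_\varphi(\Psi)\ll_\Psi(\log\lambda_\varphi)^{1-\delta/2}$ with at most $O((\log M)^{10^{20}\delta})$ exceptions $\lambda_\varphi\le M$. Huang, Thorner, and Zenz have since independently established a logarithmic rate for every $\varphi$ (see \cite{Huang,Zenz}); Huang's bound is $\|\Psi\|_{C^3}(\log t_\varphi)^{-1/50}$. Rates that save a power, outside an exceptional set, are due to Luo and Sarnak \cite{LS} and to Brumley, Thorner, and Zaman \cite{BTZ}; see \cite{WWZ} for short spectral intervals. All of these results use some smoothness of $\Psi$. In \cite{Thorner}, for example, the test function is expanded spectrally and each term is bounded separately, so its spectral coefficients must decay.

We improve \cite[Theorem 1.1(2)]{Thorner} in the class of test functions and in the rate, at the cost of a larger exceptional set. No regularity is required, and the exceptional set has density zero for every rate short of the optimal one.

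\begin{theorem}
\label{thm:main}
Let $M\ge1$ and $\eps>0$.
\begin{enumerate}
\item Let $\Psi\in L^2(\X,\mu)$ be arbitrary, and let $0\le\delta\le\frac14$. Then
\[
\Big|\mu_\varphi(\Psi)-\frac3\pi\mu(\Psi)\Big|\le\|\Psi\|_2\,M^{-\delta}
\]
for all but $O_\eps(M^{\frac12+2\delta+\eps})$ of the $\varphi$ with $\lambda_\varphi\le M$.
\item Let $\Omega\subset\X$ be compact, let $A\subseteq\Omega$ be any set of positive measure, and let $0<\eta\le1$. Then
\[
\Big|\frac{\mu_\varphi(A)}{\mu(A)}-\frac3\pi\Big|\le\eta
\]
for all but $O_{\Omega,\eps}(\eta^{-2}M^{\frac12+\eps}\operatorname{diam}(A)/\mu(A))$ of the $\varphi$ with $\lambda_\varphi\le M$.
\end{enumerate}
\end{theorem}

The implied constants do not depend on $\Psi$ or $A$, which may therefore vary with $M$. Part (2) gives equidistribution for almost all $\varphi$ as soon as the mean width $\mu(A)/\operatorname{diam}(A)$ is at least $M^{-1/2+c}$ for some fixed $c>0$. In particular, it applies to balls of radius $M^{-1/2+c}$ about any prescribed point. Assuming the Lindel\"of hypothesis, Young \cite{Young} reached radius $M^{-1/6+c}$ for every form, and Humphries \cite{Humphries} reached radius $M^{-1/2+c}$ for every form and almost every center.

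\begin{remark}
For a fixed smooth $\Psi$, part (1) is already contained in \cite{LS}, and at logarithmic rates the results of \cite{Thorner,Huang,Zenz} have far fewer exceptions. We have not been able to decide whether the factor $M^{1/2}$ in our exceptional set can be removed for general $\Psi\in L^2$ when $\delta$ is small.
\end{remark}

We deduce \cref{thm:main} from two mean square bounds. The first is the estimate of Luo and Sarnak \cite[Theorem 1.2]{LS} with the $L^2$ norm in place of a norm involving derivatives.

\begin{theorem}
\label{thm:variance}
Let $T\ge2$, $\eps>0$, and $\Psi\in L^2(\X,\mu)$.
\begin{enumerate}
\item We have
\[
\sum_{t_\varphi\le T}|D_\varphi(\Psi)|^2\ll_\eps T^{1+\eps}\|\Psi\|_2^2.
\]
\item If $\Psi$ is supported in a ball of radius $r\in[T^{-1},1]$ whose center lies in a compact set $\Omega$, then
\[
\sum_{t_\varphi\le T}|D_\varphi(\Psi)|^2\ll_{\Omega,\eps}rT^{1+\eps}\|\Psi\|_2^2.
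\]
\end{enumerate}
\end{theorem}

\begin{remark}
These bounds are sharp for every $r$, apart from $T^\eps$. Take $T$ large and $A=\{|x|\le c/T,\ 2\le y\le 2+r\}$. The odd forms with $t_\varphi\le T$ number $\gg T^2$, and they vanish on $x=0$. The local Weyl bound $\sum_{t_\varphi\le T}|\nabla\varphi|^2\ll T^4$ then gives $\sum_{\varphi\textup{ odd}}\mu_\varphi(A)\ll c^2T^2\mu(A)$. For a small constant $c$, it follows that $\gg T^2$ forms have $\mu_\varphi(A)\le\frac12\mu(A)$, whence $\sum|D_\varphi(1_A)|^2\gg rT\|1_A\|_2^2$. Thus $\|\Psi\|_2$ cannot be replaced by $\|\Psi\|_q$ with $q<2$, and the threshold $M^{-1/2}$ for the mean width in \cref{thm:main}(2) cannot be lowered.
\end{remark}

\begin{proof}[Proof of \cref{thm:main}]
Apply Chebyshev's inequality to \cref{thm:variance} with $T=2\sqrt M$. In part (2), take $\Psi=1_A$ and $r=\operatorname{diam}(A)$. If $r>1$, use \cref{thm:variance}(1) instead. If $r<1/T$, then $r/\mu(A)\gg T$ and the assertion is trivial.
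\end{proof}

Watson's formula \cite{Watson} gives the absolute values of the spectral coefficients of $|\varphi|^2$, but \cref{thm:variance} requires cancellation among them. We detect it with binary quadratic forms. Let $\mathcal Q_k$ be the set of nonzero integral forms $Q=[a,b,c]$ with $b^2-4ac=k$, and put
\[
p_Q(z)=\frac{a|z|^2+bx+c}{y}\qquad(z=x+iy).
\]
If $\Psi$ is continuous and decays rapidly in the cusp, we define a density $\nu_k(p)=\nu_k(p;\Psi)$ by requiring that
\[
\int_\R f(p)\nu_k(p)\,dp=\int_{\X}\Psi(z)\sum_{Q\in\mathcal Q_k}f(p_Q(z))\,d\mu\qquad\text{for all }f\in C_c(\R).
\]
For $k>0$, the number $\Tr_k(\Psi):=\sqrt k\,\nu_k(0)$ is the sum of the integrals of $\Psi$ over the geodesics of discriminant $k$. The other values of $\nu_k$ are integrals over parallel curves.

\begin{theorem}
\label{thm:theta}
Let $T\ge2$. If $\Psi$ is continuous and rapidly decaying, and $\mu(\Psi)=0$, then
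\[
\sum_{t_\varphi\le T}L(1,\Ad\varphi)|\mu_\varphi(\Psi)|^2\ll(\log T)^2\sum_{k\in\Z}e^{-\max\{k,0\}/(2T^2)}\int_\R\frac{|\nu_k(p)|^2e^{-2p^2}}{|p|+1/T}\,dp.
\]
\end{theorem}

The proof rests on the factorization of the theta kernel of $M_2(\Z)$ into a unary and a ternary theta series. Nelson \cite{Nelson} introduced this factorization into the study of quantum variance for fixed test functions, and Luo, Rudnick, and Sarnak \cite{LRS} had found that the limiting variance over closed geodesics matches the quantum variance. Bounding a theta lift by its Fourier expansion on a Siegel set is a device of Khayutin, Nelson, and Steiner \cite{KNS}. What we need beyond these ideas is uniformity in $\Psi$ and $T$, which we get from a theta series in two variables that are kept at distance about $2\log T$. We then estimate the right side of \cref{thm:theta} with a large sieve for closed geodesics and, for part (2), a Kakeya-type argument in the manner of C\'ordoba \cite{Cordoba}.

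\section{Properties of Maa{\ss} forms and quadratic forms}
\label{sec:properties}

We write $f\lesssim g$ to mean that $f\ll_\eps T^\eps g$, where $\eps>0$ is arbitrarily small and may change between occurrences. Implied constants may depend on any compact set that has been fixed.

\subsection{The spectral expansion}

Let $u$ run over the Hecke--Maa{\ss} newforms and the Eisenstein series $E(\cdot,\frac12+it_u)$ with $t_u\ge0$. We write $\int du$ for the sum over the former plus $\frac1{2\pi}\int_0^\infty dt_u$, and $a_u(n)$ for the Hecke eigenvalues, with $a_u(-n)=\pm a_u(n)$ according to the parity of $u$. For an Eisenstein series, $L(\frac12,u)$ means $|\zeta(\frac12+it_u)|^2$. Parseval's identity reads
\begin{equation}
\label{eqn:parseval}
D_\varphi(\Psi)=\int\langle\Psi,u\rangle\langle u,|\varphi|^2\rangle\,du.
\end{equation}
We use the bounds $t_\varphi^{-\eps}\ll L(1,\Ad\varphi)\ll t_\varphi^\eps$ \cite{HL,Iwaniec} and
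\begin{equation}
\label{eqn:weyl}
0\le L(\tfrac12,u)\ll(1+t_u)^{1/3+\eps}
\end{equation}
\cite{KS,Ivic}, as well as the spectral large sieve \cite[Chapter 7]{IK}
\begin{equation}
\label{eqn:GL2sieve}
\sum_{t_\varphi\le Y}\Big|\sum_{n\le N}c_na_\varphi(n)\Big|^2\ll(YN)^\eps(Y^2+N)\sum_{n\le N}|c_n|^2.
\end{equation}
The gamma factors in the formulas of Watson and Rankin--Selberg decay exponentially in $t_u-2t_\varphi$, so the convexity bound gives
\begin{equation}
\label{eqn:tail}
\int_{t_u>3T}|\langle u,|\varphi|^2\rangle|^2du\ll T^{-100}\qquad(t_\varphi\le T).
\end{equation}

The continuous spectrum in \eqref{eqn:parseval} can be treated without cancellation in $u$. The argument below follows the first steps of Khan and Young \cite{KY}.

\begin{lemma}
\label{lem:eisenstein}
We have $\sum_{t_\varphi\le T}\int_0^\infty|\langle E(\cdot,\tfrac12+it),|\varphi|^2\rangle|^2dt\lesssim T$.
\end{lemma}

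\begin{proof}
By a dyadic subdivision and \eqref{eqn:tail}, we may assume that $T/2<t_\varphi\le T$ and $t\le3T$. Put $U=1+t$, and group the $\varphi$ according to the dyadic size $Z$ of $1+|2t_\varphi-t|$. Then $U,Z\ll T\ll UZ$. By unfolding and Stirling's formula, the integrand is
\[
\lesssim\frac{|\zeta(\frac12+it)|^2}{U}\cdot\frac{|L(\frac12+it,\Ad\varphi)|^2}{\sqrt{TZ}}.
\]
In view of the second moment of $\zeta$, it suffices to show that $\sum|L(\frac12+it,\Ad\varphi)|^2\lesssim T\sqrt{TZ}$ for each group.

A group is covered by $\lesssim1$ intervals of length $G=T^{-\eps}\sqrt{TZ}$. Let $T_0$ be the center of one of them, and put $h(\tau)=\sum_\pm e^{-(\tau\pm T_0)^2/G^2}$. The conductor is $\asymp TUZ$, so the approximate functional equation reduces us to bounding
\[
\mathcal M=\sum_\varphi\frac{h(t_\varphi)}{L(1,\Ad\varphi)}\Big|\sum_n\frac{a_\varphi(n^2)}{n^{1/2+it}}V\Big(\frac nN\Big)\Big|^2,\qquad N^2\lesssim TUZ,
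\]
where $V$ is supported in $[1,2]$ and $V^{(j)}\lesssim_j1$. We add the continuous spectrum and apply the Kuznetsov formula. The diagonal contributes $\lesssim GT$. The Bessel transform, evaluated at $x=4\pi mn/c$, contributes negligibly unless $x\ge GT^{1-\eps}$. In that range it equals $\sum_\pm e^{\pm ix}w_\pm(x)$ up to a negligible error, where
\[
x^jw_\pm^{(j)}(x)\lesssim_j GTx^{-1/2}(1+T^2/x)^j
\]
(see \cite[Section 3]{JM} or \cite{KY}). Thus $c\lesssim N^2/(GT)$, and $T^2/x\lesssim T/G\lesssim\sqrt U$.

We apply Poisson summation in $m$ and $n$ modulo $c$. Since
\[
S(m^2,n^2;c)e(\pm2mn/c)=\sum_{d\in(\Z/c\Z)^\times}e(d(m\pm\bar dn)^2/c),
\]
the coefficient of $e((\ell m+\ell'n)/c)$ in this function is $c^{-1}$ times a sum of Gauss sums over the $d$ with $\ell\equiv\pm d\ell'$. It is therefore $\ll c^{-1/2}(\ell,c)^{1/2}(\ell',c)^{1/2}$.

To bound the Fourier integral, cut the range of $(m/N,n/N)$ smoothly into squares of side $U^{-1/2}$. Integration by parts shows that only $\lesssim1$ squares matter, and that none does unless $\ell,\ell'\lesssim cU/N$. So the integral is $\lesssim GT\sqrt c/U$. Consequently,
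\[
\mathcal M\lesssim GT+\sum_{c\lesssim N^2/(GT)}\frac{GT}{cU}\Big(\sqrt c+\frac{cU}N\Big)^2\lesssim GT+\frac{N^2}U+\frac{UN^2}{GT}\lesssim T\sqrt{TZ}.\qedhere
\]
\end{proof}

We will need point-pair invariants of small support. Suppose that $m(t)$ is even, supported in $|t|\ll Y$, constant on $|t|\le Y/4$, and satisfies $m^{(j)}\ll_jY^{-j}$. Set $m(i/2)=m(0)$. Cutting off the Fourier transform of $m$ smoothly produces a point-pair invariant $\kappa$ with Selberg transform $\widehat\kappa$ such that
\begin{equation}
\label{eqn:kernel}
\kappa\ll Y^2,\qquad\kappa(z,z')=0\ \text{ if }d(z,z')>Y^{-1+\eps},\qquad\widehat\kappa(t)=m(t)+O_C((Y+|t|)^{-C})
\end{equation}
for $t\in\R\cup\{i/2\}$ and every $C$.

A function $\Psi$ as in \cref{thm:variance}(2) is the periodization of a function $\psi$ on $\HH$, of the same norm, that is supported in a ball $B(w,r)$ with $w$ in a compact set.

\begin{lemma}
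\label{lem:localL}
For such a $\Psi$ and any $Y\ge1$,
\[
\int_{Y\le1+t_u\le2Y}|\langle\Psi,u\rangle|^2L(\tfrac12,u)\,du\ll(Y/r)^\eps\min\{rY,\sqrt{rY}\}\|\Psi\|_2^2.
\]
\end{lemma}

\begin{proof}
If $Y\ge r^{-3}$, this follows from \eqref{eqn:weyl}. If $Y\ll r^{-\eps}$, it follows from \eqref{eqn:weyl} and the local Weyl bound, which gives $\int_{t_u\le2Y}|\langle\Psi,u\rangle|^2du\ll Y^2\|\Psi\|_1^2\ll r^2Y^2\|\Psi\|_2^2$.

In the remaining range, we majorize the cutoff by a smooth weight supported on $t_u\asymp Y$ and insert the approximate functional equation
\[
L(\tfrac12,u)=\sum_{0<|n|\le Y^{1+\eps}}\frac{a_u(n)}{\sqrt{|n|}}V_{t_u}(|n|)+O_C(Y^{-C}),\qquad\partial_t^jV_t(|n|)\ll_jY^{-j}.
\]
By \eqref{eqn:kernel} and unfolding, the integral is, up to a negligible error, at most
\[
\sum_{0<|n|\le Y^{1+\eps}}\frac1{|n|}\sum_{\substack{\gamma\in M_2(\Z)\\ \det\gamma=n}}\Big|\int_\HH(\kappa_n*\psi)(\gamma z)\overline{\psi(z)}\,d\mu\Big|,
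\]
where matrices of negative determinant act on $\bar z$. Each inner integral is $\ll\min\{1,r^2Y^2\}\|\psi\|_2^2$, because $\widehat\kappa_n\ll1$ and $\kappa_n\ll Y^2$. It vanishes unless $\gamma$ moves $w$ by at most $\rho=2r+Y^{-1+\eps}$. Such matrices with $|n|\le N$ have norm $O(\sqrt N)$ and lie within $O(\rho\sqrt N)$ of one of two planes in $M_2(\R)$, so there are $O(N+\rho^2N^2)$ of them. We obtain the bound $Y^\eps\min\{1,r^2Y^2\}(1+r^2Y)\|\Psi\|_2^2$, which suffices because $Y\le r^{-3}$.
\end{proof}

\subsection{Geodesic periods}

If $k>0$, then $p_Q=\sqrt k\sinh\rho$, where $\rho$ is the signed distance to the geodesic $p_Q=0$. The definition of $\nu_k$ extends to Eisenstein series when $k$ is not a square, since the geodesics are then closed. Separating variables, and pairing $Q$ with $-Q$, we find that
\begin{equation}
\label{eqn:separation}
\nu_k(\sqrt k\,v;u)=k^{-1/2}\,\Tr_k(u)\,\phi_u(v),\qquad|\phi_u(v)|\le1.
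\end{equation}
Indeed, as a function of $\rho$ with $v=\sinh\rho$, the factor $\phi=\phi_u$ solves $\phi''+\tanh(\rho)\phi'+\lambda_u\phi=0$ with $\phi(0)=1$ and $\phi'(0)=0$, and so $\phi'^2+\lambda_u\phi^2$ decreases with $|\rho|$.

The periods $\Tr_k(u)$ vanish for odd $u$. For even $u$, we quote the following facts from Katok and Sarnak \cite{KS} and Duke, Imamo\=glu, and T\'oth \cite{DIT}. There is a Maa{\ss} form $F_u$ of weight $\frac12$ for $\Gamma_0(4)$, with spectral parameter $t_u/2$, whose $k$-th Fourier coefficient is
\[
k^{-3/4}\,\Tr_k(u)\,W_{1/4,it_u/2}(4\pi ky)
\]
for each $k>0$ for which $\Tr_k(u)$ is defined. It is a cusp form if $u$ is, and an Eisenstein series otherwise. Distinct $u$ give orthogonal spectral components, and
\begin{equation}
\label{eqn:KS}
\Big\|\int\alpha(u)F_u\,du\Big\|_2^2\asymp\int|\alpha(u)|^2\,|\Gamma(\tfrac14+\tfrac{it_u}2)|^2L(\tfrac12,u)\,du.
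\end{equation}
If $u$ is cuspidal and $k=df^2$, where $d\ge1$ is a fundamental discriminant, then Waldspurger's formula and the Shimura relation give
\begin{equation}
\label{eqn:waldspurger}
|\Tr_k(u)|^2\ll(kt_u)^\eps\frac{\sqrt k}{t_u}L(\tfrac12,u)|L(\tfrac12,u\otimes\chi_d)|\sum_{g\mid f}a_u(g)^2.
\end{equation}

The discriminants $k\le0$ are harmless.

\begin{lemma}
\label{lem:negative}
If $\Psi$ is a finite sum of cusp forms, or is supported in a fixed compact set, then the terms $k\le0$ of the sum in \cref{thm:theta} contribute $O(\|\Psi\|_2^2)$.
\end{lemma}

\begin{proof}
Let $k<0$. Then $\nu_k$ is supported on $p^2\ge|k|$, and the trivial bound for the class number gives $\nu_k(p;1)\ll|p|$ there. By Cauchy--Schwarz, $|\nu_k(p;\Psi)|^2\ll|p|\nu_k(p;|\Psi|^2)$. Hence these terms contribute
\[
\ll\|\Psi\|_2^2\sup_z\sum_{Q\textup{ definite}}e^{-2p_Q(z)^2}.
\]
For $z$ in the standard fundamental domain, a definite form with $|p_Q(z)|\le P$ has $1\le|a|\le P/y$ and $|2ax+b|\le2P$, and its coefficient $c$ lies in an interval of length $2Py$. There are $O(P^3)$ such forms, so the supremum is finite.

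If $\Psi$ is cuspidal, then $\nu_0=0$ by unfolding. On a compact set, $|p_Q(z)|\asymp|a|+|b|+|c|$ for $Q\in\mathcal Q_0$, and the Cauchy--Schwarz argument applies to $k=0$ as well.
\end{proof}

\subsection{Counting quadratic forms}

Put $B_Q(z)=Q(z,1)/y$. For $z$ in a compact set, $Q\mapsto(p_Q(z),B_Q(z))$ is a linear isomorphism $\R^3\to\R\times\mathbb C$ of bounded distortion, under which the discriminant becomes $|B|^2-p^2$. In the hyperboloid model, $p_Q$ is a linear function of the point $z$, and $B_Q(z)$ represents its gradient.

We will use the following fact twice. In a symmetric convex region of area $S$, a plane lattice of covolume $V$ has $O(1+S/V)$ primitive vectors. (Either the lattice points in the region are collinear, or there are $O(S/V)$ of them.)

\begin{lemma}
\label{lem:count}
Let $z$ lie in a compact set, let $1\le P\le R$, and let $\mathcal S=\{Q\in\R^3:|p_Q(z)|\le P,\ |B_Q(z)|\le R\}$. Then $\mathcal S$ contains $O(PR^2)$ integral forms, and among these:
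\begin{enumerate}
\item $O(R^{1+\eps})$ have any given discriminant;
\item $O(PR^{1+\eps})$ have a positive square discriminant;
\item for $0<\beta\le1$, there are $O(\beta P^2R^{2+\eps})$ pairs $Q\ne\pm Q'$ of equal discriminant with $Q-Q'\in2\beta\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $b$ and apply the divisor bound to $4ac=b^2-k$. The case $b^2=k$ gives $O(R)$ forms.

For (2), write $Q=m\ell_1\ell_2$ with $m\ge1$ and primitive linear forms satisfying $|\ell_1|\le|\ell_2|$. Then $m|\ell_1||\ell_2|\ll R$ and $m|\mathrm{Re}(\ell_1(z,1)\overline{\ell_2(z,1)})|\ll P$. Given $m$ and $\ell_1$, the vector $\ell_2$ lies in a rectangle of area $O(PR/(m|\ell_1|)^2)$. Sum $1+PR/(m|\ell_1|)^2$ over $m|\ell_1|^2\ll R$.

For (3), write $Q-Q'=m\xi$ and $Q+Q'=m'\xi'$ with $\xi,\xi'$ primitive and $1\le m,m'\ll R$. The vectors $\xi$ and $\xi'$ are orthogonal for the discriminant form. It suffices to show that for $0<\sigma,\sigma'\le2$, there are $O(\sigma\sigma'P^2R^2)$ orthogonal primitive pairs in $\sigma\mathcal S\times\sigma'\mathcal S$. By symmetry, we may assume that $\sigma\le\sigma'$.

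Given $\xi$, the lattice $\xi^\perp\cap\Z^3$ has covolume $\gg|\xi|$. If $|p_\xi|\le|B_\xi|$, then $\xi^\perp$ is transverse to the plane $p=0$, so it meets $\sigma'\mathcal S$ in area $O(\sigma'^2PR)$. Otherwise $|\xi|\ll\sigma P$, and the area is $O(\sigma'^2R^2)$. Since $2\mathcal S$ contains $O(P\rho^2)$ nonzero integral vectors of length at most $\rho$, the number of pairs is
\[
\ll P\sigma^2R^2+\sigma'^2PR\cdot P\sigma R+\sigma'^2R^2(\sigma P)^2\ll\sigma\sigma'P^2R^2.\qedhere
\]
\end{proof}

\section{Proof of \cref{thm:theta}}
\label{sec:theta}

\subsection{A theta series in two variables}

Write a matrix $\gamma\in M_2(\Z)$ of trace $m$ as
\[
\gamma=\begin{pmatrix}(m-b)/2&-c\\a&(m+b)/2\end{pmatrix},\qquad Q=[a,b,c],\qquad k=b^2-4ac\equiv m^2\pmod4.
\]
Put $q_+=(m^2+p_Q(z)^2)/4$ and $q_-=(p_Q(z)^2+k)/4=|B_Q(z)|^2/4$. Then $\det\gamma=q_+-q_-$ is an orthogonal splitting into two definite planes, and
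\begin{equation}
\label{eqn:distance}
q_-=n\sinh^2(\tfrac12d(z,\gamma z))\qquad\text{if }\det\gamma=n>0.
\end{equation}
For $\tau_j=x_j+iy_j\in\HH$, define
\[
\Theta(\tau_1,\tau_2)=\int_{\X}\Psi(z)\sum_{\gamma\in M_2(\Z)}e(\tau_1q_+-\bar\tau_2q_-)\,d\mu.
\]
The lattice $(M_2(\Z),\det)$ is even and unimodular. Hence $\Theta(\tau_1+1,\tau_2+1)=\Theta(\tau_1,\tau_2)$, and Poisson summation gives $\Theta(-1/\tau_1,-1/\tau_2)=\tau_1\bar\tau_2\Theta(\tau_1,\tau_2)$. For $H\in[T^2,2T^2]$, the function
\[
\Theta_H(g)=j(g,i)^{-1}\,\overline{j(g,iH)}^{\,-1}\,\Theta(g\cdot i,g\cdot iH),
\]
where $j$ is the usual automorphy factor, is therefore defined on $\Gamma\backslash\mathrm{SL}_2(\R)$. It has moderate growth.

Put $s=\tau_1-\bar\tau_2$. The form $Q=0$ does not contribute, as $\mu(\Psi)=0$. Separating $m$ from $Q$ gives
\begin{equation}
\label{eqn:factor}
\Theta(\tau_1,\tau_2)=\sum_{\iota=0,1}\Big(\sum_{m\equiv\iota\,(2)}e(m^2\tau_1/4)\Big)\sum_{k\equiv\iota\,(4)}e(-k\bar\tau_2/4)f_k(s),
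\end{equation}
where $f_k(s)=\int_\R e(sp^2/4)\nu_k(p)\,dp$. For $\tau_1$ in the standard fundamental domain $\mathcal D$, let $\Theta^*=\Theta-1_{y_1>1}f_0(s)$.

\begin{lemma}
\label{lem:bessel}
We have
\[
\sum_{t_\varphi\le T}L(1,\Ad\varphi)|\mu_\varphi(\Psi)|^2\ll\iint_{\substack{\tau_1\in\mathcal D\\|s|^2\le3T^2y_1y_2}}|\Theta^*(\tau_1,\tau_2)|^2\,\frac{dx_1dy_1}{y_1}\,\frac{dx_2dy_2}{y_2}.
\]
\end{lemma}

\begin{proof}
Write $g_{x,y}$ for the upper triangular matrix with positive diagonal that sends $i$ to $x+iy$. The Selberg transform of $\exp(-2\xi\sinh^2(d/2))$ is
\[
h_\xi(t)=\sqrt{8\pi/\xi}\,e^\xi K_{it}(\xi)=\sqrt{8\pi/\xi}\int_0^\infty e^{-\xi(\cosh v-1)}\cos(tv)\,dv.
\]
By \eqref{eqn:distance} and the pre-trace formula, the coefficient of $e(nx)$ in $\Theta_H(g_{x,y})$, for $n\ge1$, is
\[
\frac1{\sqrt n}\int a_u(n)W_u(ny)\langle\Psi,|u|^2\rangle\,du,\qquad W_u(y)=2ye^{-2\pi y}h_{\pi y(1+H)}(t_u).
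\]
The constant eigenfunction drops out because $\mu(\Psi)=0$. The inequality $\cos(tv)\ge1-t^2v^2/2$ shows that $W_u(y)\gg T^{-2}$ for $1\le y\le2$ and $t_u\le T$.

Fix a nonzero $V\in C_c^\infty(1,2)$ with $V\ge0$. By the Kirillov model, the representation generated by $\varphi$ contains a smooth vector $f_\varphi$ with
\[
f_\varphi(g_{x,y})=\sum_{n\ge1}\frac{a_\varphi(n)}{\sqrt n}V(ny)e(nx).
\]
Put $f=\sum_{t_\varphi\le T}\mu_\varphi(\Psi)f_\varphi$. The functions $\Theta_H\bar f$ and $|f|^2$ are continuous and bounded. Since long closed horocycles equidistribute, their integrals against the Haar probability measure are the limits, as $y\to0$, of their averages over $x\in[0,1]$.

For $W\in C_c^\infty(1,2)$, Rankin--Selberg theory gives
\[
\sum_n\frac{a_u(n)a_\varphi(n)}nW(ny)=1_{u=\varphi}\frac{L(1,\Ad\varphi)}{\zeta(2)}\int W(\xi)\frac{d\xi}\xi+O(y^{1/4}),
\]
with a constant that depends polynomially on $t_u$, $t_\varphi$, and finitely many derivatives of $W$. As $W_u$ and its derivatives decay exponentially in $t_u$, we may pass to the limit under $\int du$. If $\mathcal V$ denotes the left side of the lemma, we obtain
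\[
\langle\Theta_H,f\rangle\gg T^{-2}\mathcal V,\qquad\|f\|_2^2\asymp\mathcal V.
\]
Define $\Theta_H^*$ from $\Theta^*$ in the same way as $\Theta_H$. The term that we removed is invariant under horizontal translation in the region $y_1>1$, so it is orthogonal to the cuspidal function $f$. By Cauchy--Schwarz, $\mathcal V\ll T^4\|\Theta_H^*\|_2^2$.

Now average over $H\in[T^2,2T^2]$. We have $|\Theta_H^*|^2=y_1y_2|\Theta^*|^2/H$. Given $\tau_1$, the point $\tau_2$ runs over the circle of radius $\log H$ about $\tau_1$, on which $|s|^2/(y_1y_2)=(1+H)^2/H\le3T^2$. In polar coordinates, $d\mu(\tau_2)\asymp dH\,d\theta$. The lemma follows.
\end{proof}

\subsection{Proof of \cref{thm:theta}}

For $\tau_1\in\mathcal D$, the sums over $m$ in \eqref{eqn:factor} are bounded, and the coefficient of $f_0(s)$ in $\Theta^*$ is $O(e^{-y_1})$. We bound these factors pointwise. We then integrate over $|x_1|\le\frac12$ with $\sigma=x_1-x_2$ fixed. By Parseval's identity, the integral in Lemma~\ref{lem:bessel} is
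\begin{equation}
\label{eqn:siegel}
\ll\sum_k\iint c_k\,e^{-\pi ky_2}\int_{-S}^S|f_k(\sigma+i(y_1+y_2))|^2\,d\sigma\,\frac{dy_1dy_2}{y_1y_2}.
\end{equation}
Here $c_0=e^{-y_1}$, $c_k=1$ for $k\ne0$, and $S=T\sqrt{3y_1y_2}$. The variables satisfy
\[
y_1\ge\tfrac{\sqrt3}2,\qquad\frac1{3T^2}\le\frac{y_2}{y_1}\le3T^2,
\]
so that $S\le3T^2\min\{y_1,y_2\}$.

Split the integral defining $f_k$ at $|p|=S^{-1/2}$. Apply Cauchy--Schwarz to the inner part, and Plancherel's theorem in the variable $p^2$ to the outer part. This gives
\[
e^{-\pi ky_2}\int_{-S}^S|f_k|^2d\sigma\ll\int_\R\frac{|\nu_k(p)|^2}{|p|+S^{-1/2}}e^{-\pi y_1p^2-\pi y_2(p^2+k)}\,dp,
\]
and
\[
\frac1{|p|+S^{-1/2}}\ll\frac{1+\min\{y_1,y_2\}}{|p|+1/T}.
\]
On the support of $\nu_k$ we have $p^2+k\ge0$; in particular, $p^2\ge3$ if $k<0$. Therefore
\[
c_k\,e^{-\pi y_1p^2-\pi y_2(p^2+k)}\le\begin{cases}e^{-2p^2}e^{-k/(2T^2)}e^{-y_2}&\text{if }k>0,\\ e^{-2p^2}e^{-y_1}&\text{if }k\le0.\end{cases}
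\]
For $j=1,2$, the integral of $(1+y_j)e^{-y_j}/(y_1y_2)$ over our range is $O((\log T)^2)$. Inserting these bounds in \eqref{eqn:siegel} completes the proof.\qed

\section{Proof of \cref{thm:variance}}
\label{sec:variance}

For $K\ge1$ and $v\in\R$, put
\[
\mathcal N(K,v;\Psi)=\sum_{K\le k<2K}|\nu_k(\sqrt k\,v;\Psi)|^2.
\]
Substitute $p=\sqrt k\,v$ in \cref{thm:theta}. For $\Psi$ as in that theorem and Lemma~\ref{lem:negative}, we obtain
\begin{equation}
\label{eqn:reduction}
\sum_{t_\varphi\le T}|D_\varphi(\Psi)|^2\lesssim\|\Psi\|_2^2+\sum_{K=1,2,4,\dots}e^{-K/(2T^2)}\int_\R\frac{\mathcal N(K,v;\Psi)\,e^{-2Kv^2}}{|v|+1/(T\sqrt K)}\,dv.
\end{equation}
The weight in the $v$-integral has total mass $O(\log T)$.

\subsection{A large sieve for closed geodesics}

We thicken a horocycle in the Kirillov model, as in the work of Venkatesh \cite{Venkatesh} on period bounds.

\begin{lemma}
\label{lem:sieve}
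Let $K,Y\ge1$, and let $\alpha(u)$ be square-integrable and supported on $Y\le1+t_u\le2Y$. Then
\[
\sum_{K\le k<2K}\frac1k\Big|\int\alpha(u)\Tr_k(u)\,du\Big|^2\ll\Big(\frac{\sqrt K}Y+\frac Y{\sqrt K}\Big)\int|\alpha(u)|^2L(\tfrac12,u)\,du,
\]
where squares $k$ are omitted unless $\alpha$ is supported on cusp forms.
\end{lemma}

\begin{proof}
Each nonzero $F_u$ generates a unitary principal series of the metaplectic group. Its Kirillov model consists of functions on $\R^\times$. It contains $C_c^\infty(0,\infty)$, and the two half-lines are orthogonal. We normalize the invariant norm so that its square is $\int|W(y)|^2dy/y$ on the positive half-line. The vector $F_u$ restricts to $W_{1/4,it_u/2}(4\pi y)$ there, and
\[
\int_0^\infty W_{1/4,it/2}(4\pi y)^2\frac{dy}y\asymp(1+t)^{1/2}e^{-\pi t/2}\asymp(1+t)|\Gamma(\tfrac14+\tfrac{it}2)|^2
\]
by \cite[7.611.4]{GR} and Stirling's formula.

Fix $V\in C_c^\infty(0,\infty)$ with $V=1$ on $[1,4]$. Let $F_u^V$ be the corresponding automorphic function, and put $f=\int\alpha(u)F_u^V\,du$. Let $\partial$ denote the derivative along $n^-(\xi)=\left(\begin{smallmatrix}1&0\\ \xi&1\end{smallmatrix}\right)$. By the Casimir equation, it sends $V$ to a constant multiple of $yV''+\frac{1+t_u^2}{4y}V$. Thus \eqref{eqn:KS} gives
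\[
\|f\|_2^2+Y^{-4}\|\partial f\|_2^2\ll\mathcal E:=\frac1Y\int|\alpha(u)|^2L(\tfrac12,u)\,du.
\]

Let $\Sigma$ be the left side of the lemma. For $1/K\le y\le2/K$, Bessel's inequality and Sobolev's inequality give
\[
\frac{\Sigma}{\sqrt K}\ll\int_0^1|f(g_{x,y})|^2dx\ll Y^2\int_0^1\int_0^{Y^{-2}}(|f|^2+Y^{-4}|\partial f|^2)(g_{x,y}n^-(\xi))\,d\xi\,dx.
\]
Integrate this against $dy/y^2$, which has total mass $K/2$, and note that $y^{-2}dx\,dy\,d\xi$ is a Haar measure. The bottom row $y^{-1/2}(\xi,1)$ of $g_{x,y}n^-(\xi)$ lies in a symmetric rectangle of area $O(K/Y^2)$. For $\gamma\in\Gamma$, the bottom row of $\gamma g$ is a primitive vector of $\Z^2g$ that determines $\gamma$ up to a translation. So our region covers each point of $\Gamma_0(4)\backslash\mathrm{SL}_2(\R)$ at most $O(1+K/Y^2)$ times. Hence $\sqrt K\,\Sigma\ll(Y^2+K)\mathcal E$, as required.
\end{proof}

Large values of $L(\frac12,u)$ are a problem only when $K$ is small, and they are rare enough that we can remove them.

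\begin{lemma}
\label{lem:sieve2}
If $\alpha$ is supported on the cusp forms with $Y\le1+t_u\le2Y$, then
\[
\sum_{K\le k<2K}\frac1k\Big|\sum_u\alpha(u)\Tr_k(u)\Big|^2\ll(\sqrt K+Y^{1+\eps})\sum_u|\alpha(u)|^2.
\]
\end{lemma}

\begin{proof}
For the $u$ with $L(\frac12,u)\le\sqrt K$, apply Lemma~\ref{lem:sieve} with $L(\frac12,u)\ll\min\{Y,\sqrt K\}$. If any $u$ remain, then $K\ll Y$ by \eqref{eqn:weyl}. For these $u$, and for $k=df^2\in[K,2K)$, \eqref{eqn:waldspurger} gives
\begin{align*}
\sum_u|\Tr_k(u)|^2&\ll Y^{-1+\eps}\max_{g\mid f}\sum_{t_u\le2Y}L(\tfrac12,u)^2|L(\tfrac12,u\otimes\chi_d)|a_u(g)^2\\
&\le Y^{-1+\eps}\max_{g\mid f}\Big(\sum_{t_u\le2Y}L(\tfrac12,u)^4\Big)^{1/2}\Big(\sum_{t_u\le2Y}|a_u(g)^2L(\tfrac12,u\otimes\chi_d)|^2\Big)^{1/2}.
\end{align*}
By the approximate functional equation and the Hecke relations, the last two sums are controlled by mean squares of linear forms in the $a_u(n)$. These have lengths $O(Y^{2+\eps})$ and $O(Y^{1+\eps}dg^2)$, and their coefficients have $\ell^2$ norm $O(Y^\eps)$. Since $dg^2\ll Y$, both sums are $O(Y^{2+\eps})$ by \eqref{eqn:GL2sieve}. So $\sum_u|\Tr_k(u)|^2\ll Y^{1+\eps}$, and Cauchy--Schwarz finishes the proof.
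\end{proof}

\subsection{Proof of \cref{thm:variance}(1)}

By Cauchy--Schwarz, Lemma~\ref{lem:eisenstein} handles the continuous spectrum in \eqref{eqn:parseval}, and \eqref{eqn:tail} handles the terms with $t_u>3T$. We may therefore assume that $\Psi$ is a combination of cusp forms with $t_u\le3T$. For each $v$, we use \eqref{eqn:separation} and apply Lemma~\ref{lem:sieve2} to the dyadic pieces of $\alpha(u)=\langle\Psi,u\rangle\phi_u(v)$. This gives
\[
\mathcal N(K,v;\Psi)\lesssim(\sqrt K+T)\|\Psi\|_2^2,
\]
and the result follows from \eqref{eqn:reduction}.\qed

\subsection{Geodesics through a small ball}

When $\Psi$ has small support, Lemma~\ref{lem:sieve} is not enough for $K\le T/r$, and it does not cover square discriminants. We treat both cases geometrically. Suppose that
\begin{equation}
\label{eqn:ranges}
T^{-1}\le\delta\le r\le1,\qquad\delta\lesssim T^{-1},\qquad K\lesssim T^2,\qquad|v|\le K^{-1/2}\log T.
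\end{equation}
For $Q\in\mathcal Q_k$ with $K\le k<2K$, put $\widehat Q=Q/\sqrt k$, and define
\[
S_Q=\{z\in B(w,r):|p_{\widehat Q}(z)-v|\le\delta\},\qquad G_k=\sum_{Q\in\mathcal Q_k}1_{S_Q}.
\]
Let $\mathcal K$ be the set of all $k\in[K,2K)$ if $K\le T/r$, and the set of squares in $[K,2K)$ otherwise.

\begin{lemma}
\label{lem:kakeya}
For any complex numbers $b_k$,
\[
\Big\|\sum_{k\in\mathcal K}b_kG_k\Big\|_{L^2(\HH)}^2\lesssim Kr\delta\sum_{k\in\mathcal K}|b_k|^2.
\]
\end{lemma}

\begin{proof}
We consider only those $Q$ with $S_Q\ne\emptyset$, and we let $N_k$ be their number in $\mathcal Q_k$. They satisfy $p_Q(z)\lesssim1$ for $z\in S_Q$, as well as $p_Q(w)\lesssim1+r\sqrt K$ and $B_Q(w)\lesssim\sqrt K$. Lemma~\ref{lem:count} gives
\begin{equation}
\label{eqn:Nk}
N_k\lesssim\sqrt K,\qquad\sum_kN_k\lesssim K(1+r\sqrt K),\qquad\sum_kN_k^2\lesssim K(1+r\sqrt K)^2.
\end{equation}
The level curves of $p_{\widehat Q}$ have length $O(r)$ in $B(w,r)$, and its gradient has length at least $1$. Hence $\mu(S_Q)\ll r\delta$.

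By Cauchy--Schwarz, the left side of the lemma is $\ll r\delta\sup_z(\sum_{k\in\mathcal K}N_kG_k(z))\sum|b_k|^2$. If $K\le r^{-2}(\log T)^2$, then the supremum is at most $\sum N_k^2\lesssim K$. If $\mathcal K$ consists of squares, then $\sum_kG_k(z)\lesssim\sqrt K$ by Lemma~\ref{lem:count}(2) at the point $z$, and the supremum is again $\lesssim K$.

It remains to treat $r^{-2}(\log T)^2<K\le T/r$. Put $P=r\sqrt K$, so that $1\ll P^2\le rT$. Now $|v|\le r$, and therefore $p_{\widehat Q}(w)\ll r$ and $|B_{\widehat Q}(w)|\asymp1$. We may split the forms into $O(1)$ classes, in each of which the $\widehat Q$ lie in a set of sufficiently small diameter, and treat one class.

Suppose that $S_Q$ meets $S_{Q'}$. Let $\beta\le1$ be a dyadic number of size $\max\{|\widehat Q-\widehat Q'|,\delta/r\}$. At a common point, $p_{\widehat Q}$ and $p_{\widehat Q'}$ differ by at most $2\delta$, and so do the lengths of their gradients. If $|\widehat Q-\widehat Q'|$ exceeds a large multiple of $\delta$, then the gradients make an angle $\asymp|\widehat Q-\widehat Q'|$. The map $z\mapsto(p_{\widehat Q}(z),p_{\widehat Q'}(z))$ is then at most two-to-one, with Jacobian $\asymp|\widehat Q-\widehat Q'|$ on $S_Q\cap S_{Q'}$. In all cases, we find that
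\[
\mu(S_Q\cap S_{Q'})\ll\delta^2/\beta,\qquad p_{\widehat Q-\widehat Q'}(w)\ll r\beta,\qquad B_{\widehat Q-\widehat Q'}(w)\ll\beta.
\]
Tile $\R\times\mathbb C$, in the coordinates $(p,B)$ at $w$, by boxes $\theta$ of dimensions $r\beta\times\beta\times\beta$. Let $N(k,\theta)$ count the $Q\in\mathcal Q_k$ in our class with $\widehat Q\in\theta$. A pair with parameter $\beta$ lies in boxes that are $O(1)$ steps apart, so these pairs contribute
\[
\ll\frac{\delta^2}\beta\sum_\theta\Big(\sum_k|b_k|N(k,\theta)\Big)^2.
\]
There are $O(\log T)$ values of $\beta$, and each has $\beta rT\gg1$. So it suffices to prove that the matrix $N(k,\theta)$ has squared operator norm $\lesssim\beta KrT$. We split it into pieces.

By Lemma~\ref{lem:count}(3), the entries that are at least $2$ have sum of squares $\lesssim\beta KP^2\le\beta KrT$. The other entries are $0$ or $1$. If $\beta\ge1/P$, then their sum of squares is at most $\sum N_k\lesssim KP\le\beta KP^2$.

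Suppose finally that $\beta<1/P$. By \eqref{eqn:Nk}, the rows with $N_k>rT$ contain at most $(rT)^{-1}\sum N_k^2\lesssim K$ nonzero entries, which is acceptable. The other rows have sums $\lesssim\min\{rT,\sqrt K\}$. The forms $Q$ with $\widehat Q$ in a given box lie in a parallelepiped with edges $O(\sqrt K)$, $O(\beta\sqrt K)$, and $O(\beta P)$. Thus each column has sum $O(\sqrt K+\beta K)$. Schur's test bounds the squared norm of this last piece by $\lesssim K+\beta KrT$, which is also acceptable.
\end{proof}

\subsection{Proof of \cref{thm:variance}(2)}

Normalize $\|\Psi\|_2=1$, and put $\delta=T^{-1+2\eps}$. We may assume that $T$ is large and, after enlarging $r$, that $r\ge\delta$. Take $\kappa$ as in \eqref{eqn:kernel}, with $Y=T$ and $m=1$ on $[-3T,3T]$, and put $\Psi_1=\kappa*\Psi$. Then $\mu(\Psi_1)\ll r$. By \eqref{eqn:parseval} and \eqref{eqn:tail}, $D_\varphi(\Psi)=D_\varphi(\Psi_1)+O(T^{-10})$.

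Fix a smooth compactly supported $\Psi_0$ with $\mu(\Psi_0)=1$, and put $\Psi_2=\Psi_1-\mu(\Psi_1)\Psi_0$. By part (1), the subtracted term contributes $\lesssim r^2T$ to the mean square. We apply \eqref{eqn:reduction} to $\Psi_2$. The trivial bound $\nu_k(p;\Psi_2)\ll T^2(k+p^2)^{3/2}$ disposes of the terms with $K>(T\log T)^2$ or $|v|>K^{-1/2}\log T$. So it suffices to prove, under \eqref{eqn:ranges}, that
\[
\mathcal N(K,v;\Psi_2)\lesssim rT.
\]

Consider first the $k\in\mathcal K$. There are $\lesssim T/r$ of them, and $\nu_k(\sqrt k\,v;\Psi_0)\lesssim1$ by Lemma~\ref{lem:count}(1). Thus $\mu(\Psi_1)\Psi_0$ contributes $\lesssim rT$. Any point of $B(w,r)$ within $T^{-1+\eps}$ of the curve $p_{\widehat Q}=v$ lies in $S_Q$, so \eqref{eqn:kernel} gives
\[
|\nu_k(\sqrt k\,v;\Psi_1)|\le\frac1{\sqrt k}\sum_{Q\in\mathcal Q_k}\int_{p_{\widehat Q}=v}|\kappa*\psi|\,ds\lesssim\frac T{\sqrt K}\int_\HH|\psi|\,G_k\,d\mu.
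\]
By the dual form of Lemma~\ref{lem:kakeya}, $\Psi_1$ contributes $\lesssim(T^2/K)\cdot Kr\delta\lesssim rT$.

For the remaining $k$, we have $K>T/r$, and $k$ is not a square. The spectral expansion of $\Psi_2$ converges locally uniformly, so we may integrate it term by term and use \eqref{eqn:separation}. By Lemma~\ref{lem:sieve}, the term $\mu(\Psi_1)\Psi_0$ contributes $O(r^2\sqrt K)$. By Lemmas~\ref{lem:sieve} and~\ref{lem:localL}, the part of $\Psi_1$ with $Y\le1+t_u\le2Y$ contributes
\[
\lesssim Y^\eps\Big(\frac{\sqrt K}Y\cdot rY+\frac Y{\sqrt K}\sqrt{rY}\Big)\Big(1+\frac YT\Big)^{-10}\lesssim rT\Big(1+\frac YT\Big)^{-8},
\]
where we used $T/r<K\lesssim T^2$. Summing over dyadic $Y$ with Minkowski's inequality completes the proof.\qed

\end{document}
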